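\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ri}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wl}{\trianglelefteq}
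\newcommand{\cov}{\mathrm{cov}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Edge universality for the Anderson model on random regular graphs\\ up to the Lifshitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest eigenvalues of $A/\sqrt{d-1}+V$, where $A$ is the adjacency matrix of a random $d$-regular graph on $N$ vertices, $d\ge3$ is fixed, and $V$ is a bounded centered i.i.d.\ potential with maximal value $W$. Suppose that $W(\log_{d-1}\log N)^2$ is at most a constant smaller than $\pi^2/4$. We prove that the largest nontrivial eigenvalues then converge, around a random edge, to the $\mathrm{Airy}_1$ point process. The second eigenvalue has Tracy--Widom fluctuations for $W\ll N^{-1/6}$ and Gaussian fluctuations for $W\gg N^{-1/6}$, with an independent sum of the two in between. The constant $\pi^2/4$ is sharp: above it, $N^{1-o(1)}$ eigenvalues leave the edge. Thus edge universality at fixed degree, previously known without disorder, survives disorder of size $(\log\log N)^{-2}$.
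\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the extreme eigenvalues of a random regular graph whose vertices carry a random potential. We ask how much local disorder edge universality tolerates when the degree stays bounded.

The effect of local disorder on the spectral edge was first understood for the Erd\H{o}s--R\'enyi graph $G(N,p)$, where the disorder comes from the degrees. The Tracy--Widom law holds for $p\gg N^{-2/3}$ \cite{EKYY,LS2}. Huang, Landon and Yau \cite{HLY} discovered that at smaller $p$ the edge of the spectrum is itself random, and that its Gaussian fluctuations hide the Tracy--Widom law. This description was extended to $Np\ge N^{\varepsilon}$ in \cite{HK,HY}. When $Np$ is of order $\log N$, rare neighborhoods push eigenvalues beyond the edge \cite{ADK}. The random edge in \cite{HLY,HK,HY} comes from a finite expansion in $1/(Np)$, so these works need a degree that grows polynomially.

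Random regular graphs have no such disorder. Friedman \cite{Fr} located their second eigenvalue. Edge universality was proved for certain growing degrees in \cite{BHKY}, and for every fixed $d\ge3$ by Huang, McKenzie and Yau \cite{HMY}. Their argument uses that almost all neighborhoods are identical, so that the local Green's function is described by one number.

The basic model with both bounded degree and disorder is the Anderson model on a random regular graph. Its spectral type on the infinite tree is studied in \cite{AAT,Kl,AW}. On the finite graph, a mobility edge is established in \cite{LL}, and bulk universality at weak disorder in \cite{OAI}. At the edge the potential produces a doubly exponential Lifshitz tail \cite{BST,BS,HS}. To our knowledge, the law of the extreme eigenvalues was known only for disorder $W\ll N^{-2/3}$, where it follows from \cite{HMY} and Weyl's inequality. For dense Wigner matrices with a random potential, the edge statistics and a transition at $W\asymp N^{-1/6}$ are found in \cite{Jo,LS1}.

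Our first main result proves $\mathrm{Airy}_1$ statistics for every fixed degree and every disorder strength below a threshold of order $(\log\log N)^{-2}$. In particular it gives the transition of \cite{HLY} at bounded degree. No density is assumed, so Bernoulli potentials are included. Our second main result shows that the Lifshitz tail becomes visible exactly at this threshold.

Since no power of $(\log\log N)^{-2}$ is smaller than $N^{-2/3}$, the edge cannot be found by a finite expansion. We define it as the point where the cavity equations of the given graph and potential have a real solution with a degenerate linearization. A Riccati equation controls this solution in the worst neighborhoods, and its blow-up time produces the constant $\pi^2/4$. The null vector of the linearization turns the resolvent identity into one exact self-consistent equation. We evaluate that equation with a single switching of two edges. In the resulting quadratic terms the disorder only causes a relative error $o(1)$. The linear term is sensitive to the disorder at all orders, and we show that it is negligible by an isotropic estimate.

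Several ingredients come from earlier work. The limit is identified by the theorem of Bourgade and Huang \cite{BH} that loop equations characterize the Airy process. Switchings were used to derive self-consistent and loop equations in \cite{BHKY,HMY,HHW}. The passage to non-backtracking variables weighted by tree Green's functions appears in \cite{An}. Our tail bounds follow the exchangeable pair method of \cite{Ch}, and one coarse estimate uses the polynomial method of \cite{CGTV}. We do not use the results of \cite{HMY}.

\emph{Organization.} The rest of this section contains the model and the results. Sections \ref{s:rig} and \ref{s:stat} prove edge rigidity and Airy statistics for graphs conditioned to have logarithmic girth. Section \ref{s:comp} removes the conditioning and proves the main results. The appendices construct the random edge and supply the coarse estimates.

\emph{Conventions.} Constants $C$ (large) and $\fc$ (small) may depend on $d$, on the law of the potential, and on other fixed parameters. We write $X\lesssim Y$ for $X\le CY$, and $X\ll Y$ for $X/Y\to0$. Each $o(1)$ is bounded by a deterministic sequence tending to zero. For matrices it refers to the operator norm. An event has overwhelming probability if its complement has probability $O(N^{-D})$ for every $D$. The letter $D$ always denotes an arbitrarily large fixed number. We set
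\begin{equation}
K=d-1,\quad \alpha=K^{-1/2},\quad \tau=\frac{\alpha}{1-\alpha^2},\quad n=Nd,\quad r=\log_K\log N,\quad \cA=\frac{d(d-1)}{(d-2)^2},\quad \fh=\frac1{\cA N},
\end{equation}
and $\delta=10^{-3}$.

\subsection{The Anderson model on random regular graphs}

\begin{definition}\label{d:model}
Fix $d\ge3$ and a bounded random variable $\xi$ with mean $0$, variance $\varsigma^2$ and essential supremum $1$. For $Nd$ even, let $A$ be the adjacency matrix of a uniform simple $d$-regular graph on $N$ vertices. Let $(\xi_x)$ be independent copies of $\xi$, independent of $A$. For $W=W(N)\ge0$ put
\[
H=\alpha A+V,\qquad V=\operatorname{diag}(W\xi_x),\qquad \cX=\frac1N\Tr V .
\]
The eigenvalues of $H$ are $\lambda_1\ge\dots\ge\lambda_N$.
\end{definition}

The eigenvalue $\lambda_1=\alpha d+O(W)$ is the trivial one. We write $\mathfrak a_1>\mathfrak a_2>\cdots$ for the $\mathrm{Airy}_1$ point process. It is the limit of $N^{2/3}(\mu_i-2)$ for the GOE eigenvalues $\mu_i$, and $\mathfrak a_1$ has the Tracy--Widom law.

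\subsection{Main Results}

\begin{theorem}\label{t:main}
Let $H$ be as in Definition \ref{d:model}, with $W\le\fb/r^2$ for a constant $0<\fb<\pi^2/4$. There are a deterministic $L\in[2,2+CW^2]$ and, on an extension of the probability space, a random variable
\begin{equation}\label{e:E}
E=L+\cX+O_{\bP}\Big(\frac{W}{r\sqrt N}+N^{-0.9}\Big)
\end{equation}
such that for every fixed $k$,
\begin{equation}\label{e:airy}
(\cA N)^{2/3}(\lambda_2-E,\dots,\lambda_{k+1}-E)\longrightarrow(\mathfrak a_1,\dots,\mathfrak a_k)
\end{equation}
in distribution. The convergence also holds conditionally on any sequence of events that depend only on $V$ and have probability bounded away from zero.
\end{theorem}

The gaps $\lambda_i-\lambda_{i+1}$, $2\le i\le k$, therefore have the GOE limit throughout this range. The eigenvalues themselves go through a transition.

\begin{corollary}\label{c:main}
Under the assumptions of Theorem \ref{t:main}, let $\mathfrak g$ be a standard Gaussian independent of $\mathfrak a_1$.
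\begin{enumerate}
\item If $WN^{1/6}\to t\in[0,\infty)$, then $(\cA N)^{2/3}(\lambda_2-L)\to\mathfrak a_1+\cA^{2/3}\varsigma t\,\mathfrak g$ in distribution.
\item If $WN^{1/6}\to\infty$, then $\sqrt N(\lambda_2-L)/(\varsigma W)\to\mathfrak g$ in distribution.
\end{enumerate}
\end{corollary}

The next theorem shows that Theorem \ref{t:main} is false for every $\fb>\pi^2/4$.

\begin{theorem}\label{t:sharp}
Let $H$ be as in Definition \ref{d:model}, with $\fb/r^2\le W\le1$ for a constant $\fb>\pi^2/4$. There is $\fc>0$ such that, with probability $1-o(1)$, at least $N^{1-o(1)}$ eigenvalues of $H$ exceed $2+\fc W$.
\end{theorem}

\begin{remark}
For $W=\fb/r^2$, the ratio $(\lambda_2-2)/W$ tends to zero below the threshold and is bounded away from zero above it. We do not determine the local statistics of the eigenvalues in Theorem \ref{t:sharp}. For $W=0$, Theorem \ref{t:main} gives another proof of the limit law of the largest eigenvalues in \cite{HMY}.
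\end{remark}

\section{Edge Rigidity for Graphs of Large Girth}\label{s:rig}

We encode a graph by a perfect matching $a\mapsto\bar a$ of the $n$ half-edges, and write $x_a$ for the vertex of $a$. A uniform matching is the configuration model. Conditioned to be simple, it gives the graph of Definition \ref{d:model}. \emph{Until Section \ref{s:comp}, and in the appendices, $H$ is built from a graph $\cG$ that is uniform among the matchings of girth larger than $R=\lfloor\delta\log_KN\rfloor$, and $W$ is as in Theorem \ref{t:main}.}

Write $c\sim a$ if $c\ne a$ and $x_c=x_a$. The brackets $\av{\cdot}$ denote the average over all free half-edge indices, and $\|f\|_p=\av{|f|^p}^{1/p}$. The non-backtracking operator $(Pf)_a=K^{-1}\sum_{c\sim a}f_{\bar c}$ is doubly stochastic. The random edge $E$ is defined, together with real vectors $m=1+u$ and $\psi$, by
\begin{equation}\label{e:fold}
\frac1{m_a}=E-V_{x_a}-(Pm)_a,\qquad \psi_a=m_a^2(P\psi)_a,\qquad \av\psi=1 .
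\end{equation}
The first equation is the cavity recursion of \cite{AAT}. The second says that its linearization has a null vector.

\begin{proposition}\label{p:fold}
There are constants $C_0,C_1$ and a set of pairs $(\cG,V)$ of overwhelming probability, called regular, with the following property. For a regular pair, \eqref{e:fold} has a unique solution with
\begin{equation}\label{e:foldbd}
\max_a|u_a|\le\rho:=C_0/r,\qquad C_1^{-1}\le\psi_a\le C_1 .
\end{equation}
It satisfies $\|u\|_2+\|\psi-1\|_2\lesssim W$ and $0\le E-2-\cX\lesssim W^2$.
\end{proposition}

The proof is in Appendix \ref{a:fold}. We work with regular pairs from now on. By Friedman's theorem \cite{Fr} we can choose $\kappa_0\to0$, with $\kappa_0\ge1/r$, such that the graph of Definition \ref{d:model} has $\lambda_2(\alpha A)\le2+\kappa_0/4$ with probability $1-o(1)$. Our spectral parameter is $z=E+w$, with $w=\kappa+\ri\eta$ in
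\[
\cD=\cD_+\cup N^{-2/3}\mathcal K,\qquad \cD_+=\{0\le\kappa\le\kappa_0,\ N^{-2/3}\le\eta\le2\kappa_0\}.
\]
Here $\mathcal K$ is any fixed compact subset of the upper half plane. Let $G=(z-H)^{-1}$, let $e_x$ be the coordinate vectors, and define
\begin{equation}\label{e:defQ}
\phi_a=e_{x_a}-\alpha m_ae_{x_{\bar a}},\qquad Q_{ab}=\phi_a^TG\phi_b-m_a\mathbf 1_{b=a}+\alpha m_am_b\mathbf 1_{b=\bar a},\qquad s=\av{Q_{aa}} .
\end{equation}
The function $s(w)$ plays the role of the Stieltjes transform, centered at its value at the edge. We put $v_a=\sqrt\eta\,G\phi_a$ and $y_a=|v_a|^2$, so that $-\Im Q_{ab}=v_a^*v_b$ and $-\Im s=\av y$. The control parameters are
\[
\Upsilon=\frac{\eta}{|w|^{1/2}}+N^{-1/3-\delta},\qquad M=N\eta|w|^{1/2},\qquad \Lambda=\min(M,N^\delta)^{1/2}.
\]
Let $\Omega(w)$ be the event that the pair is regular and
\begin{align}
\max_{x,x'}\Big|G_{xx'}-\frac{\alpha^{\dist(x,x')}}{1-\alpha^2}\Big|&\le\kappa_0^{1/4},\label{e:A1}\\
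\max_ay_a&\le N^{5\delta}\Upsilon.\label{e:A2}
\end{align}

\begin{theorem}\label{t:rig}
The event $\Omega(w)$ has overwhelming probability, uniformly in $w\in\cD$. Uniformly in $w\in\cD_+$,
\begin{equation}\label{e:rig}
\bP\big(|s|>2|w|^{1/2}\ \text{ or }\ \av y>C\Upsilon\big)\lesssim e^{-\fc\Lambda}+N^{-D}.
\end{equation}
\end{theorem}

The proof takes up the rest of this section. In Sections \ref{s:sce}--\ref{s:mom} we work on $\Omega(w)$ and use the random parameters
\[
Y=\av y+\Upsilon,\qquad\Theta=|s|+|w|^{1/2}.
\]
They satisfy
\begin{equation}\label{e:sizes}
\eta\le\Upsilon\lesssim\sqrt\eta,\qquad Y\lesssim\Theta=o(1),\qquad \frac1{N\eta}\lesssim N^{-1/3}\lesssim\Theta,\qquad \frac1{N\eta}\le\frac\Theta M .
\end{equation}

\subsection{Construction of the self-consistent equation}\label{s:sce}

Let $\Phi$ be the $n\times N$ matrix with rows $\phi_a^T$, and let $J$ be the matrix of $a\mapsto\bar a$. We have $\|\Phi\|\lesssim1$, and $e_{x_a}$ is a combination of $\phi_a,\phi_{\bar a}$ with bounded coefficients. The Ward identity $\eta G^*G=-\Im G$ gives
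\begin{equation}\label{e:ward}
|\Im G_{x_ax_a}|\lesssim y_a+y_{\bar a},\qquad \frac1n\sum_b|Q_{ab}|^2\lesssim\frac{y_a}{N\eta}+\frac1N,\qquad \frac{\Tr G^*G}{N^2}\lesssim\frac{\av y}{N\eta}.
\end{equation}
If $m=1$, then $\Phi^T\Phi=d(1+\alpha^2)-2\alpha A$ and $\Phi^TJ\Phi=(1+\alpha^2)A-2\alpha d$. Hence
\begin{equation}\label{e:PhiPhi}
\Phi^T\Phi=n\fh+2(z-H)+o(1),\qquad \Phi^TJ\Phi=-\alpha d(z-H)+o(1).
\end{equation}

The first equation of \eqref{e:fold} gives $\phi_a=\alpha m_a\sum_{c\sim a}\phi_{\bar c}+m_a(E-H)e_{x_a}$. Therefore
\begin{align}
G\phi_a&=\alpha m_a\sum_{c\sim a}G\phi_{\bar c}+m_a(1-wG)e_{x_a},\label{e:rec}\\
Q_{ab}&=\alpha m_a\sum_{c\sim a}Q_{\bar cb}-wm_a(G\phi_b)_{x_a}\qquad(b\not\sim a).\label{e:recQ}
\end{align}
In \eqref{e:recQ}, the term $m_a\phi_b^Te_{x_a}$ has cancelled against the constants in \eqref{e:defQ}. By \eqref{e:fold}, the number
\[
g_{x_a}=\frac{m_a}{1-\alpha^2m_am_{\bar a}}=\Big(E-V_{x_a}-\alpha^2\sum_{c:\,x_c=x_a}m_{\bar c}\Big)^{-1}
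\]
depends only on the vertex. Since $g_{x_a}/m_a=g_{x_{\bar a}}/m_{\bar a}$, the positive vector $\ell_a=(1-\alpha^2)^2g_{x_a}^2\psi_{\bar a}$ satisfies
\begin{equation}\label{e:ell}
P^T\ell=\ell/m^2,\qquad \max\ell\lesssim1,\qquad\|\ell-1\|_2\lesssim W .
\end{equation}
Define the bounded real kernel
\begin{equation}\label{e:omega}
\omega_{ab}=\frac{\alpha(1-\alpha^2)^2m_a}{(1-\alpha^2m_am_b)^2}\Big(\frac{K\psi_a}{m_a^2}-\psi_b\Big)=\frac1\tau+O(\rho+|\psi_a-1|+|\psi_b-1|).
\end{equation}

\begin{proposition}\label{p:sce}
On $\Omega(w)$ we have $\av{\omega_{a\bar a}Q_{a\bar a}}=(1+o(1))w$ and $|\Im\av{\omega_{a\bar a}Q_{a\bar a}}|\lesssim\eta+|w|\av y$.
\end{proposition}

\begin{proof}
By \eqref{e:A1}, $(G\phi_a)_{x_a}=1+o(1)$ and $(G\phi_{\bar a})_{x_a}=o(1)$. Put $\Sigma_a=\sum_{c\sim a}Q_{\bar c\bar a}$. One application of \eqref{e:recQ} gives $Q_{a\bar a}=\alpha m_a\Sigma_a+o(w)$. Two applications give
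\begin{equation}\label{e:diag}
\frac{Q_{aa}}{m_a^2}=\alpha^2\sum_{c\sim a}Q_{\bar c\bar c}+\alpha^2\Big(\sum_{c\sim a}\Sigma_c-\Sigma_a\Big)-(1+o(1))w .
\end{equation}
Multiply by $\ell_a$ and average. The diagonal entries of $Q$ cancel exactly by \eqref{e:ell}. The coefficient of $\Sigma_a$ is $\alpha^2(\sum_{c\sim a}\ell_c-\ell_a)=\alpha m_a\omega_{a\bar a}$. This proves the first claim. The factor multiplying $w$ is an average of bounded real multiples of entries $G_{xx'}$ with $\dist(x,x')\le1$. Its imaginary part is $O(\av y)$, which proves the second claim.
\end{proof}

\subsection{Switching two edges}

Choose half-edges $a,b$ independently and uniformly, and choose $a'\sim a$ uniformly. Put
\[
p=\overline{a'},\qquad S=\{a,\bar a,b,\bar b\},\qquad U=S\cup\{p\}.
\]
Given $\cG$, the half-edges $p$ and $b$ are independent and uniform. The switched graph $\tilde\cG$ pairs $a$ with $b$ and $\bar a$ with $\bar b$. Bars always refer to $\cG$. A tilde denotes a quantity computed from $(\tilde\cG,V)$ at the same $w$, and $\nabla f=\tilde f-f$.

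Call the switching admissible if, after the two edges are deleted, their four endpoints are at mutual distance at least $R$. For each $a$ this excludes a fraction $O(N^{\delta-1})$ of the $b$. The map $(\cG,a,b)\mapsto(\tilde\cG,a,\bar a)$ is an involution on admissible triples, and it preserves the girth condition. With both sides restricted to admissible switchings, it follows that
\begin{equation}\label{e:exch}
\bE\av{F(\cG;a,\bar a,p)}=\bE\av{F(\tilde\cG;a,b,p)}
\end{equation}
for every $F$, which may also depend on $V$.

Put $\Delta_c=|\nabla m_c|+|\nabla\psi_c|$. For a nonnegative vector $f$, write $f_U=\max_{i\in U}f_i$.

\begin{proposition}\label{p:stab}
Let $(\cG,V)$ be regular. For the admissible switchings with $(\tilde\cG,V)$ regular,
\[
|\nabla E|\lesssim\rho/N,\qquad \sum_c\Delta_c^{4/3}\lesssim1,\qquad \av{\Delta_U^2}\le N^{-3/4+o(1)} .
\]
In particular $\sum_c\Delta_c^2\lesssim1$ and $n^{-1}\sum_c\Delta_c\lesssim N^{-3/4}$.
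\end{proposition}

This is also proved in Appendix \ref{a:fold}. Let $q=\max_{i,j\in U}|Q_{ij}|$. Inserting \eqref{e:A1} in \eqref{e:defQ} shows that $q=o(1)$ for admissible switchings. A subscript $S$ denotes the $S\times S$ block of $Q$ or $J$, or the rows of $\Phi$ in $S$. Put $X=\tau(\tilde J_S-J_S)$.

\begin{lemma}\label{l:switch}
Suppose that the switching is admissible, both pairs are regular, and $\cG$ satisfies \eqref{e:A1}. Let $\hat G=(E+w-\tilde H)^{-1}$. For $i,j\in U$,
\begin{align}
\hat G-G&=G\Phi_S^T(X+o(1))\Phi_SG,\label{e:s1}\\
\hat G\tilde\phi_i&=G\phi_i+\sum_{l\in S}O\big(q+\min(\Delta_U,\rho)\big)G\phi_l,\label{e:s2}\\
|\nabla Q_{ij}|&\lesssim q^2+\Delta_U+y_U/(N\eta).\label{e:s3}
\end{align}
Moreover $\tilde Q_{ab}=Q_{ab}+(Q_SXQ_S)_{ab}+\cE$, where
\begin{equation}\label{e:s4}
|\cE|\le o\Big(q^2+\frac{y_U}{N\eta}\Big)+C\Delta_U(q+\Delta_U),\qquad|\Im\cE|\lesssim\Big(o(q)+\Delta_U+\frac1{N\eta}\Big)y_U .
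\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ be the restriction to the four endpoints, $G_S=\Pi G\Pi^T$, $\mathsf m=\operatorname{diag}(m_i)_{i\in S}$ and $\mathsf F=1-\alpha\mathsf mJ_S$. Then $\Phi_S=\mathsf F\Pi$ and
\[
Q_S=\mathsf F\big(G_S-(\mathsf m^{-1}-\alpha J_S)^{-1}\big)\mathsf F^T .
\]
By the Schur complement formula, $\mathsf C=(G_S^{-1}+\alpha J_S)^{-1}$ and $G_S^{-1}\Pi G$ do not change when $(G,J)$ is replaced by $(\hat G,\tilde J)$. The inverses are bounded because $q=o(1)$. With $\mathsf R=\mathsf C-\mathsf m$ and $\mathsf T=\alpha J_S\mathsf F^{-1}$, the resolvent identity gives
\begin{equation}\label{e:RT}
Q_S=(1-\mathsf R\mathsf T)^{-1}\mathsf R,\qquad \hat Q_S=(1-\hat{\mathsf R}\tilde{\mathsf T})^{-1}\hat{\mathsf R},\qquad\hat{\mathsf R}=\mathsf R-\nabla\mathsf m .
\end{equation}
Here $\hat Q$ is defined like $\tilde Q$, with $\hat G$ in place of $\tilde G$. We have $\tilde{\mathsf T}-\mathsf T=X+o(1)$, since $(1-\alpha J_S)^{-1}=(1+\alpha J_S)/(1-\alpha^2)$. So $\hat Q_S$ is a power series in $Q_S$ and $\nabla\mathsf m$ with real coefficients, of the form
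\[
\hat Q_S=Q_S-\nabla\mathsf m+Q_SXQ_S+o(q^2)+O(\Delta_U(q+\Delta_U)).
\]
The derivative of the remainder in $Q_S$ is $o(q)+O(\Delta_U)$, and $|\Im Q_{ij}|\le y_U$. As $\nabla\mathsf m$ is diagonal, this proves \eqref{e:s4} for $\hat Q$.

Next, $\Phi_SG=(\mathsf m+O(q))\,G_S^{-1}\Pi G$. Comparing with the same formula for $\hat G$ proves \eqref{e:s2} for $i\in S$. The resolvent identity reads
\[
\hat G-G=G\Phi_S^T\,(\mathsf F^T)^{-1}\alpha(\tilde J_S-J_S)\tilde{\mathsf F}^{-1}\,\tilde\Phi_S\hat G,
\]
and the middle factor is $X+o(1)$. This proves \eqref{e:s1}. Since $\tilde\phi_p=\phi_p-\alpha(\nabla m_p)e_{x_a}$, \eqref{e:s1} gives \eqref{e:s2} for $i=p$. Pairing \eqref{e:s2} with $\tilde\phi_p$ gives the remaining cases of \eqref{e:s3} for $\hat Q$.

Finally, $\tilde G-\hat G=-(\nabla E)\hat G\tilde G$ with $\nabla E=o(1/N)$. Passing from $\hat G$ to $\tilde G$ changes each $v_i$ by a relative amount $o(1/(N\eta))$, and each $Q_{ij}$ by $o(y_U/(N\eta))$.
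\end{proof}

Apply \eqref{e:s1} and Proposition \ref{p:stab} to $s=n^{-1}\Tr\Phi G\Phi^T-\av m$. On $\Omega(w)$ we obtain
\begin{equation}\label{e:ds}
\nabla s=\frac1n\Tr\big(X\Phi_SG\Phi^T\Phi G\Phi_S^T\big)+o\Big(\frac{y_U+Y}{N\eta}\Big)+O(N^{-3/4}).
\end{equation}
The last error comes from $\nabla m$, and its imaginary part is $O(N^{-3/4}\max y)$. Hence
\begin{equation}\label{e:dsY}
|\nabla s|\lesssim\frac{y_U+Y}{N\eta}+N^{-3/4},\qquad|\nabla Y|\lesssim\frac{y_U+Y}{N\eta}+N^{-0.7}Y .
\end{equation}

\subsection{Moments of the self-consistent equation}\label{s:mom}

In this subsection we assume that $\Omega(w)$ has overwhelming probability. Expectations are restricted to an event $\Omega\subset\Omega(w)$ of overwhelming probability, and terms with a tilde are restricted to admissible switchings within $\Omega$. All quantities are polynomially bounded, so leaving $\Omega$ costs $O(N^{-D})$ in \eqref{e:exch}. Adding or removing the inadmissible switchings costs $O(N^{\delta-1})$ times the maximum of the integrand. By \eqref{e:A1} and \eqref{e:A2}, this is covered by the stated errors in each use below.

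A \emph{weight} is a function $0\le Z\le N^C$ of $(\cG,V)$ with $|\nabla Z|\lesssim N^{-0.3}Z$ for all admissible switchings within $\Omega$. We write
\[
F\wl F'\qquad\text{if}\qquad \bE[FZ]\le\bE[F'Z]+O(N^{-D})\quad\text{for every weight }Z.
\]
By \eqref{e:dsY}, all fixed powers of $\Theta$ and $Y$ are weights. We may therefore multiply both sides of $\wl$ by them.

\begin{lemma}\label{l:second}
Let $q'$ be the largest modulus of an off-diagonal entry of $Q_S$. Then
\[
\av{q^2}\wl C\Theta^2,\qquad\av{q'^2}\wl(C/M+o(1))\Theta^2,\qquad\av{y^2}\wl CY^2 .
\]
\end{lemma}

\begin{proof}
Call $Q_{ij}$ a cross entry if $i\in\{a,\bar a,p\}$ and $j\in\{b,\bar b\}$. By \eqref{e:ward}, its mean square is at most $(C/M+o(1))\Theta^2$. By \eqref{e:s3}, $\av{|\nabla Q_{ij}|^2}=o(\av{q^2}+\Theta^2)$. So \eqref{e:exch} gives
\[
\av{|Q_{a\bar a}|^2+|Q_{p\bar a}|^2}\wl C\Theta^2/M+o(\av{q^2}+\Theta^2),\qquad
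\Re\av{Q_{pp}\overline{Q_{\bar a\bar a}}}\wl|s|^2+o(\av{q^2}+\Theta^2).
\]
Squaring \eqref{e:diag} and averaging, we find
\[
\av{|Q_{aa}|^2}\le\frac32\Big(\frac1K\av{|Q_{aa}|^2}+\frac{K-1}K\Re\av{Q_{pp}\overline{Q_{\bar a\bar a}}}\Big)+C\av{|Q_{p\bar a}|^2}+C|w|^2 .
\]
As $K\ge2$, the first term can be absorbed on the left. The only remaining entry, $Q_{ap}$, is expressed by \eqref{e:recQ} through entries of the types already bounded. Thus $\av{q^2}\wl C\Theta^2+o(\av{q^2})$, and the first two claims follow.

By \eqref{e:rec},
\begin{equation}\label{e:recv}
|v_a|\le(\alpha+o(1))\sum_{c\sim a}|v_{\bar c}|+o(|v_{\bar a}|)+C\sqrt\eta .
\end{equation}
Taking fourth powers and using Young's inequality gives $\av{y^2}\le\frac3{2K}\av{y^2}+C\av{y_py_{\bar a}}+C\eta^2$. By \eqref{e:exch} and \eqref{e:s2}, $\av{y_py_{\bar a}}\wl2Y^2+o(\av{y^2})$. This proves the third claim.
\end{proof}

The linear term $\av{\omega_{ab}Q_{ab}}$ needs a better bound than \eqref{e:ward} provides. For $\iota=(j,k)$ with $j\ge0$ and $k\in\{0,1\}$, put
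\[
f^\iota_a=(u_a/\sqrt\rho)^j(\psi_a-1)^k,\qquad\mathsf f_\iota=\av{f^\iota_a\phi_a}\in\mathbb R^N .
\]
Let $\mathsf f$ be the matrix with columns $\mathsf f_\iota$. Its Hilbert--Schmidt norm is $O(N^{-1/2})$. Define
\[
\cN=\sqrt\eta\,\|G\mathsf f\|_{\rm HS},\qquad\cI=\|\mathsf f^TG\mathsf f\|_{\rm HS},\qquad\nu_a=|\phi_a^TG\mathsf f|,\qquad\cT=\cN/\sqrt{N\eta}.
\]
Directly from the definitions and \eqref{e:A2},
\begin{equation}\label{e:nu}
\|\nu\|_2\lesssim\cT\lesssim\frac1{N\eta},\qquad\nu_a\lesssim\sqrt{\frac{y_a}{N\eta}}\lesssim N^{-0.16}.
\end{equation}

\begin{lemma}[Isotropic estimate]\label{l:iso}
With $\vartheta=\Theta+N^{-0.3}$, we have $\cN^2\wl C\vartheta^2Y$ and $\cI\wl o(\Theta^2)$. In particular $\cN^2\wl o(\Theta Y)$ and $\cT^2\wl o(\Theta^2)$.
\end{lemma}

\begin{proof}
Let $\mathsf q$ be either $\sqrt\eta\,\mathrm{Id}$ or $\mathsf f$. Consider the row vectors $t_a=\phi_a^TG\mathsf q$ and $\cL_\iota=\av{f_a^\iota t_a}$, and put $\|\cL\|^2=\sum_\iota|\cL_\iota|^2$. In the first case $|t_a|=\sqrt{y_a}$ and $\|\cL\|=\cN$. In the second, $|t_a|=\nu_a$ and $\|\cL\|=\cI$. Inserting \eqref{e:rec} and regrouping gives
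\begin{equation}\label{e:Lrec}
\cL_\iota=\av{F^\iota_a(u_{\bar a},\psi_{\bar a})\,t_{\bar a}}+O\big(2^{-j}(N^{-1/2}\|\mathsf q\|+|w|\|t\|_2)\big).
\end{equation}
Here $F^\iota_a(u,\psi)=\alpha\sum_{c\sim a}m_cf^\iota_c$, where $(m_c,\psi_c)$ is computed from \eqref{e:fold} with $(u_{\bar a},\psi_{\bar a})$ replaced by the variables $(u,\psi)$. Explicitly,
\[
1/m_c=1-u/K+O(\rho),\qquad\psi_c=m_c^2\big(1+(\psi-1)/K+\beta_{ac}\big),
\]
where $\beta_{ac}$ is bounded and its mean absolute value is $o(1)$. The function $F_a^\iota$ is affine in $\psi$ and analytic in $u$. On the disk $|u|\le\frac32\sqrt\rho$ we have $u_c/\sqrt\rho=u/(K\sqrt\rho)+o(1)$, which has modulus at most $0.8$. By Cauchy's estimates,
\[
F_a^\iota(u_b,\psi_b)=\sum_{\iota'}T^a_{\iota\iota'}f_b^{\iota'},\qquad|T^a_{\iota\iota'}|\lesssim0.8^{\,j+j'},\qquad\av{T^a_{\iota\iota'}}=K^{1/2-j-k}\mathbf 1_{\iota=\iota'}+o(1).
\]
By the middle bound, the last relation also holds in Hilbert--Schmidt norm.

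Take the inner product of \eqref{e:Lrec} with $\cL_\iota Z$ and apply \eqref{e:exch}. We then remove the tildes. The change $\nabla F_a^\iota$ has root mean square $O(0.9^jN^{-0.3})$, by Proposition \ref{p:stab}. Since $a$ and $b$ are independent, the main term factorizes into $\sum_{\iota'}\av{T^a_{\iota\iota'}}\cL_{\iota'}$. The numbers $K^{1/2-j-k}$ are bounded away from $1$. We can thus solve for $\bE|\cL_\iota|^2Z$ and sum over $\iota$, which gives
\begin{equation}\label{e:Lmain}
\|\cL\|^2\wl C\Big(\vartheta^2\|t\|_2^2+\frac{\|\mathsf q\|^2}N+N^{2\delta-2}\max|t|^2+\av{|\nabla t_b|}^2+\av{|\tilde t_b|\,\|\nabla\cL\|}\Big).
\end{equation}
To bound the increments we use \eqref{e:s1}, \eqref{e:s2}, the identity $\tilde G-\hat G=-(\nabla E)\hat G\tilde G$, and
\[
\sqrt\eta\,\|\hat G\mathsf f\|_{\rm HS}\lesssim\cN+\nu_U\sqrt{y_U},\qquad\|\nabla\mathsf f\|_{\rm HS}\le N^{-1+o(1)},\qquad\sqrt\eta\,\|\tilde G\nabla\mathsf f\|_{\rm HS}\le N^{-0.7}\sqrt Y .
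\]
The first of these follows from \eqref{e:s1}, and the others from Proposition \ref{p:stab}.

For $\mathsf q=\sqrt\eta\,\mathrm{Id}$ we get
\[
|\nabla t_b|\lesssim(q+\Delta_U+\vartheta)\sqrt{y_U},\qquad\|\nabla\cL\|\lesssim\nu_U\sqrt{y_U}+\frac{\cN}{N\eta}+N^{-0.7}\sqrt Y\lesssim N^{5\delta-1/2}.
\]
Also $\av{y_U\nu_U}\lesssim N^{5\delta}\Upsilon\cT\lesssim\vartheta\sqrt Y\cN$. So \eqref{e:Lmain} becomes $\cN^2\wl C(\av{q^2}+\vartheta^2)Y+C\vartheta\sqrt Y\cN$, and Lemma \ref{l:second} gives the bound on $\cN$. The last display also shows that $\cN^2+N^{-0.38}$ is a weight.

For $\mathsf q=\mathsf f$ we get, using \eqref{e:nu},
\[
|\nabla t_b|\lesssim(q+\Delta_U)\nu_U+o(\Theta)\sqrt{\frac{y_U}{N\eta}},\qquad\|\nabla\cL\|\lesssim\nu_U^2+\cT^2+N^{-0.8}\lesssim N^{-0.16}(\nu_U+\cT)+N^{-0.8}.
\]
So \eqref{e:Lmain} becomes $\cI^2\wl C(\av{q^2}+\Theta^2+N^{-0.1})\cT^2+o(\Theta^4)$. Lemma \ref{l:second} with the weight $\cN^2+N^{-0.38}$ gives $\av{q^2}\cT^2\wl C\Theta^2\cT^2+o(\Theta^4)$. Finally, $\cT^2\wl C\vartheta^2\Theta^2$, where $\vartheta=o(1)$ and $\vartheta^2\lesssim N^{1/15}\Theta^2$. Hence $\cI^2\wl o(\Theta^4)$. Since $\Theta^{-2}$ is a weight, $\cI\wl o(\Theta^2)$ follows.
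\end{proof}

\begin{proposition}\label{p:loop}
Let $Z$ be a weight and let $Z'$ be a complex function of $(\cG,V)$ with $|Z'|\le Z$. Up to errors $O(N^{-D})$,
\begin{align}
\bE\Big[(s^2-w+\fh^2\Tr G^2)Z'+\av{\tilde\omega_{ab}\tilde Q_{ab}\nabla Z'}\Big]&=o(1)\,\bE[\Theta^2Z],\label{e:loop}\\
\bE\Big[\Im(s^2)Z+\av{\tilde\omega_{ab}\Im\tilde Q_{ab}\nabla Z}\Big]&\le\bE\Big[\big(C\eta+(CM^{-1/2}+o(1))\Theta Y\big)Z\Big].\label{e:loopim}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{e:exch}, $\bE[\av{\omega_{a\bar a}Q_{a\bar a}}Z']=\bE\av{\tilde\omega_{ab}\tilde Q_{ab}(Z'+\nabla Z')}$. Proposition \ref{p:sce} evaluates the left side, so it remains to evaluate $\av{\tilde\omega_{ab}\tilde Q_{ab}}$. Call a term \emph{negligible} if its modulus is $\wl o(\Theta^2)$ and the modulus of its imaginary part is $\wl(CM^{-1/2}+o(1))\Theta Y$. We use Lemmas \ref{l:second} and \ref{l:iso} and the Cauchy--Schwarz inequality throughout.

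We have $|\nabla\omega_{ab}|\lesssim\Delta_U$ and $\av{\Delta_U^2}=o(\Theta^2)$. With \eqref{e:s4}, this allows us to replace $\tilde\omega_{ab}\tilde Q_{ab}$ by $\omega_{ab}(Q_{ab}+(Q_SXQ_S)_{ab})$ at negligible cost. Here
\begin{equation}\label{e:eight}
\begin{split}
\tau^{-1}(Q_SXQ_S)_{ab}={}&Q_{aa}Q_{bb}+Q_{ab}^2+Q_{a\bar a}Q_{\bar bb}+Q_{a\bar b}Q_{\bar ab}\\
&-Q_{aa}Q_{\bar ab}-Q_{a\bar a}Q_{ab}-Q_{ab}Q_{\bar bb}-Q_{a\bar b}Q_{bb}.
\end{split}
\end{equation}
By \eqref{e:omega}, $\omega_{ab}=\sum\gamma_{\iota\iota'}f^\iota_af^{\iota'}_b$ with real coefficients and $\sum|\gamma_{\iota\iota'}|\lesssim1$. So $\av{\omega_{ab}Q_{ab}}$ is $O(\cI+1/N)$, with imaginary part $O(\cN^2)$. It is negligible.

Similarly, for $i\in\{a,\bar a\}$ the average of $\omega_{ab}Q_{ib}$ over $b$ is $O(\nu_i+1/N)$, with imaginary part $O(\sqrt{y_i}\,\cN)$. The same holds with $a$ and $b$ exchanged. The second line of \eqref{e:eight} is therefore negligible.

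In the first line, the last three terms have imaginary part $O(q'y_U)$, which is within the allowed error. We may replace $\tau\omega_{ab}$ by $1$ in this line at negligible cost. For the first and third terms this follows from $\|\psi-1\|_2=o(1)$, because the averages over $a$ and $b$ factorize. For the second and fourth we use that, by \eqref{e:ward}, a cross entry satisfies
\begin{equation}\label{e:crossw}
\av{(|\psi_a-1|+|\psi_b-1|)^2|Q_{ij}|^2}\lesssim\|\psi-1\|_2\|y\|_2/(N\eta)+1/N .
\end{equation}

Now $\av{Q_{aa}Q_{bb}}=s^2$. By \eqref{e:PhiPhi} and \eqref{e:ward},
\[
\av{Q_{ab}^2}=\frac{\Tr(G\Phi^T\Phi)^2}{n^2}+O(N^{-1})=\fh^2\Tr G^2+o(\Theta^2),\qquad
\av{Q_{a\bar b}Q_{\bar ab}}=\frac{\Tr(G\Phi^TJ\Phi)^2}{n^2}+O(N^{-1})=o(\Theta^2).
\]
Proposition \ref{p:sce} and \eqref{e:omega} give $|\av{Q_{a\bar a}}|\le C|w|+o(\av{q^2}^{1/2})$, which disposes of the third term.
\end{proof}

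\subsection{Proof of Theorem \ref{t:rig}}

We first derive the averaged bound from the entrywise bounds.

\begin{proposition}\label{p:avg}
Let $w\in\cD_+$, and suppose that $\Omega(\kappa+\ri\eta')$ has overwhelming probability, uniformly in $\eta'\in[\eta,2\kappa_0]$. Then \eqref{e:rig} holds at $w$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ exceeds a large constant. Put $\varepsilon=1/100$, $F=(s^2-w)/|w|$, and
\[
Z=\exp\big(\Lambda(\min(|F|,\varepsilon)-\varepsilon)\big),\qquad Z'=Z\,\overline F/\max(|F|,\varepsilon/4).
\]
By \eqref{e:dsY}, $Z$ is a weight and $|\nabla Z'|\lesssim\Lambda Z|\nabla s|/|w|^{1/2}$. By Lemma \ref{l:second}, the term with $\nabla Z'$ in \eqref{e:loop} is at most
\[
C\Lambda(M^{-1}+N^{-1/12})\bE[\Theta^2Z]\lesssim\Lambda^{-1}\bE[\Theta^2Z].
\]
Also $|\fh^2\Tr G^2|\lesssim\Theta^2/M$ and $\Theta^2\lesssim|w|(1+|F|)$. Hence
\[
\bE\Big[\Big(|F|-\frac\varepsilon4-\Big(\frac C\Lambda+o(1)\Big)(1+|F|)\Big)Z\Big]\lesssim N^{-D}.
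\]
The integrand is at least $\varepsilon/2$ when $|F|\ge\varepsilon$, and it is always at least $-e^{-\varepsilon\Lambda/2}$. So $\bP(|F|\ge\varepsilon)\lesssim e^{-\fc\Lambda}+N^{-D}$.

Apply this bound at $\kappa+2^j\ri\eta$ for $j=0,1,\dots$, up to the first $j$ with $2^j\eta\ge\kappa$. Outside an event of probability $O(e^{-\fc\Lambda}+N^{-D})$, $s$ is within $\varepsilon|w|^{1/2}$ of $\pm\sqrt w$ at each of these points. At the last point the sign is $-$, since $\Im s<0$. The sign propagates downwards, because
\[
|s(\kappa+\ri\eta')-s(\kappa+2\ri\eta')|\le|\Im s(\kappa+2\ri\eta')|
\]
keeps $\Re s$ negative when $\eta'<\kappa$. Thus the event $\mathcal B=\{|s+\sqrt w|\le\varepsilon|w|^{1/2}\}$ has $\bP(\mathcal B^c)\lesssim e^{-\fc\Lambda}+N^{-D}$.

Next let $Z_1=\min(1,Y/(C_2\Upsilon))^\Lambda$ for a large constant $C_2$, and use $Z=Z_1/(\Theta Y)$ in \eqref{e:loopim}. By \eqref{e:dsY},
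\[
|\nabla Z|/Z\lesssim\Lambda(1+y_U/Y)/(N\eta)+N^{-0.4}.
\]
So $Z$ is a weight. Since $|\Im\tilde Q_{ab}|\lesssim y_U$, Lemma \ref{l:second} bounds the term with $\nabla Z$ by $(C/\Lambda+o(1))\bE Z_1$. As $\Im(s^2)=-2\av y\Re s$, we obtain
\[
\bE\Big[\Big(\frac{-2\av y\Re s-C\eta}{\Theta Y}-\frac C\Lambda-o(1)\Big)Z_1\Big]\lesssim N^{-D}.
\]
The bracket is bounded. On $\mathcal B$ we have $-2\Re s\ge|w|^{1/2}\ge\Theta/3$, and always $\eta\le\Theta\Upsilon$. So the bracket is at least $1/6$ on $\mathcal B\cap\{Y\ge C_2\Upsilon/2\}$. When $Y<C_2\Upsilon/2$ we have $Z_1\le2^{-\Lambda}$. Therefore $\bP(Y\ge C_2\Upsilon)\lesssim2^{-\Lambda}+\bP(\mathcal B^c)+N^{-D}$.
\end{proof}

The entrywise bounds start from the following coarse estimate, proved in Appendix \ref{a:cover}. Put $\eta_0=(\log N)^{-1/2}$.

\begin{proposition}\label{p:coarse}
Let $w\in\cD_+$. If $\eta\ge\eta_0$, then for every regular pair the left side of \eqref{e:A1} is $O(\kappa_0^{1/2})$, and $\max y\lesssim\sqrt\eta$. If $\eta\ge N^{-\delta}$, then $\av{(y-C\sqrt\eta)_+}\lesssim N^{-1/5}$ with overwhelming probability.
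\end{proposition}

Fix $\kappa\in[0,\kappa_0]$, regard all quantities as functions of $\eta$, and put $B(\eta)=\min(\eta^{1/4},N^{2\delta}\Upsilon)$. We use that $\eta y_a$ is increasing, $y_a/\eta$ is decreasing, $B(\eta)\le B(2\eta)\le2B(\eta)$, and
\begin{equation}\label{e:deta}
|\partial_wG_{xx'}|\lesssim\max y/\eta .
\end{equation}
The next lemma upgrades a bound at most half-edges to a bound at all of them.

\begin{lemma}\label{l:sup}
Let $N^{-2/3}\le\eta_1\le\eta_0$. Suppose that for each fixed $\theta>0$, uniformly in $\eta\in[\eta_1,\eta_0]$, the fraction of half-edges with $y_a>\theta B$ is at most $N^{-\delta/5}$ with overwhelming probability. Then with overwhelming probability $\max y\le4B$ on all of $[\eta_1,\eta_0]$.
\end{lemma}

\begin{proof}
For $\eta\ge\eta_1$ and a constant $\mathsf k$, let $\Xi_{\mathsf k}$ be the event that the pair is regular and $\max y\le\mathsf kB$ on $[\eta,\eta_0]$. By Proposition \ref{p:coarse} and \eqref{e:deta}, it implies \eqref{e:A1} on this interval. By \eqref{e:s1}, an admissible switching to a regular pair maps $\Xi_{\mathsf k}$ into $\Xi_{C\mathsf k}$. Put $\pi_{\mathsf k}(\theta)=\bP(\Xi_{\mathsf k},\,y_a(\eta)>\theta B(\eta))$, with $a$ uniform.

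On $\Xi_{\mathsf k}$, \eqref{e:recv} reads $|v_a|\le\alpha\sum_{c\sim a}|v_{\bar c}|+o(\sqrt B)$. Suppose that $y_a>\theta B$. Since $\alpha\le2^{-1/2}$, either some $\bar c$ has $|v_{\bar c}|>\frac54|v_a|$, or two of them have $y_{\bar c}>2\fc\theta B$. In the first case we move to $\bar c$ and repeat. This can happen only a bounded number of times, because $y\le\mathsf kB$. Consequently
\[
\pi_{\mathsf k}(\theta)\lesssim\bP\big(\Xi_{\mathsf k},\ \min(y_p,y_{\bar a})>2\fc\theta B\big).
\]
Requiring the switching to be admissible costs a factor of at most $2$. We now apply \eqref{e:exch}. By \eqref{e:s2}, $|\nabla v_p|+|\nabla v_b|=o(\sqrt B)$. Since $p$ and $b$ are independent given $(\cG,V)$,
\[
\pi_{\mathsf k}(\theta)\lesssim\bP\big(\Xi_{C\mathsf k},\ \min(y_p,y_b)>\fc\theta B\big)+N^{-D}\lesssim N^{-\delta/5}\pi_{C\mathsf k}(\fc\theta)+N^{-D}.
\]
A bounded number of iterations gives $\pi_4(1)\lesssim N^{-D}$.

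We have $\max y\le B$ at $\eta_0$. If this bound first fails at the dyadic point $\eta=2^{-j}\eta_0\ge\eta_1$, then $\Xi_4$ holds at $\eta$, so this event has probability at most $n\pi_4(1)$. A union bound over $j$ and monotonicity finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rig}]
For $\eta\ge N^{-\delta}$ we have $B=\eta^{1/4}$. So Proposition \ref{p:coarse} verifies the hypothesis of Lemma \ref{l:sup} with $\eta_1=N^{-\delta}$.

Put $\eta_*=N^{-2/3+\delta}$, and suppose that the hypothesis holds for some $\eta_1\in[\eta_*,N^{-\delta}]$. Let $\eta_2=\max(\eta_*,N^{-\delta/10}\eta_1)$. By the lemma, $\max y\lesssim N^{\delta/10}B(\eta_1)$ on $[\eta_2,\eta_1]$. Together with Proposition \ref{p:coarse} and \eqref{e:deta}, this shows that $\Omega(\kappa+\ri\eta)$ has overwhelming probability for all $\eta\ge\eta_2$. For these $\eta$ we have $M\ge N^\delta$, so Proposition \ref{p:avg} gives $\av y\lesssim\Upsilon$ with overwhelming probability. Since $B/\Upsilon\gtrsim N^{\delta/4}$ for $\eta\le N^{-\delta}$, Markov's inequality verifies the hypothesis with $\eta_2$ in place of $\eta_1$.

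After a bounded number of steps we reach $\eta_*$. For $N^{-2/3}\le\eta\le\eta_*$, monotonicity gives $\max y\lesssim N^\delta B(\eta_*)\lesssim N^{4\delta}\Upsilon$, and \eqref{e:deta} gives \eqref{e:A1}. Points of $N^{-2/3}\mathcal K$ are handled by comparison with $\ri N^{-2/3}$, where each $y_a$ has the same order. This proves the first claim, and Proposition \ref{p:avg} gives the second.
\end{proof}

\section{Edge Statistics for Graphs of Large Girth}\label{s:stat}

\begin{theorem}\label{t:girth}
For any real $\zeta_1,\dots,\zeta_k$, the counts $\#\{i:E+\fh^{2/3}\zeta_j<\lambda_i\le E+\kappa_0/2\}$ converge jointly in distribution to the counts $\#\{i:\mathfrak a_i>\zeta_j\}$. The same holds conditionally on events $\mathcal V$ that depend only on $V$ and have $\bP(\mathcal V)\ge\fc$. With probability $1-o(1)$, no eigenvalue lies in $[E+\kappa_0/4,E+3\kappa_0/4]$.
\end{theorem}

We use the following case of the criterion of Bourgade and Huang.

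\begin{theorem}[{\cite[Theorem 1.12]{BH}}, $\beta=1$]\label{t:BH}
Let $\fs_N(\zeta)=c_N+\sum_i(\mathsf x_i-\zeta)^{-1}$, with a random real $c_N$ and finitely many random real points $\mathsf x_i$. Suppose that on events of probability $1-o(1)$, all moments of $\fs_N(\zeta)$ are finite for $\zeta\notin\mathbb R$. Suppose also that, with the expectation restricted to these events,
\begin{equation}\label{e:BH}
\bE\Big[\big(\fs_N'(\zeta_1)+\fs_N(\zeta_1)^2-\zeta_1\big)\prod_{j=2}^k\fs_N(\zeta_j)+2\sum_{j=2}^k\partial_{\zeta_j}\frac{\fs_N(\zeta_1)-\fs_N(\zeta_j)}{\zeta_1-\zeta_j}\prod_{l\ne1,j}\fs_N(\zeta_l)\Big]\to0
\end{equation}
for every $k\ge1$, uniformly on compact subsets of $\mathbb C\setminus\mathbb R$. Then the point process $\{\mathsf x_i\}$ converges in distribution to $\mathrm{Airy}_1$ in the vague topology.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:girth}]
We first exclude eigenvalues to the right of the microscopic window. Take $\eta=N^{-2/3}$ and $\kappa=j\eta\le\kappa_0$. By \eqref{e:PhiPhi}, an eigenvalue within $\eta$ of $E+\kappa$ forces $\av y\gtrsim N^{-1/3}$. On the other hand $\Upsilon\le N^{-1/3}(j^{-1/2}+N^{-\delta})$ and $M\ge j^{1/2}$. Summing \eqref{e:rig} over $j\ge j_0$ gives
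\begin{equation}\label{e:tight}
\lim_{j_0\to\infty}\limsup_{N\to\infty}\bP\big(H\text{ has an eigenvalue in }[E+j_0N^{-2/3},E+3\kappa_0/4]\big)=0 .
\end{equation}
It remains to verify \eqref{e:BH} on the set of regular pairs, for $\mathsf x_i=\fh^{-2/3}(\lambda_i-E)$.

The function $-s$ maps the upper half plane to itself. Hence $|s(w)|\lesssim t|s(\ri tN^{-2/3})|$ for $w\in N^{-2/3}\mathcal K$ and $t\ge1$. By \eqref{e:rig}, all moments of $N^{1/3}\Theta(w)$ are bounded there.

Let $w_j=\fh^{2/3}\zeta_j$, $s_j=s(w_j)$ and $G_j=G(w_j)$. Points in the lower half plane are treated by complex conjugation. We apply \eqref{e:loop} at $w_1$, on the intersection of the events $\Omega(w_j)$, with
\[
Z'=\mathbf 1_{\mathcal V}\prod_{j\ge2}s_j,\qquad Z=\prod_{j\ge2}\Theta(w_j).
\]
Since $|\nabla s_j|\lesssim N^{5\delta-2/3}$, only the terms of $\nabla Z'$ that are linear in the $\nabla s_j$ contribute. Put $T=\Phi G_j^2\Phi^T$. By \eqref{e:s3}, \eqref{e:crossw}, \eqref{e:ds}, \eqref{e:PhiPhi} and Lemma \ref{l:second},
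\[
\tilde\omega_{ab}\tilde Q_{ab}=\tau^{-1}Q_{ab}+o(N^{-1/3}),\qquad\nabla s_j=2\tau\fh\,(T_{ab}+T_{\bar a\bar b}-T_{a\bar a}-T_{b\bar b})+o(N^{-2/3}).
\]
These errors are in mean square over $(\cG,V,a,b)$, also after multiplication by fixed powers of the weights $N^{1/3}\Theta(w_l)$. The main terms have size $N^{-1/3}$ and $N^{-2/3}$ in the same sense. By \eqref{e:PhiPhi} and \eqref{e:ward}, with errors now in weighted mean,
\[
\av{Q_{ab}T_{ab}}=\fh^2\Tr G_1G_j^2+o(1),\qquad\av{Q_{ab}T_{\bar a\bar b}}=o(1).
\]
For the other two terms we average $Q_{ab}$ over its free index. They are then bounded by $CN^{2/3}(\cT(w_1)+1/N)\|y(w_j)\|_2$, which is $o(1)$ by Lemmas \ref{l:second} and \ref{l:iso}. We conclude that
\begin{equation}\label{e:micro}
\bE\Big[\mathbf 1_{\mathcal V}\Big((s_1^2-w_1+\fh^2\Tr G_1^2)\prod_{j\ge2}s_j+2\fh^3\sum_{j\ge2}\Tr(G_1G_j^2)\prod_{l\ne1,j}s_l\Big)\Big]=o(N^{-(k+1)/3}).
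\end{equation}

By the resolvent identity and \eqref{e:PhiPhi},
\[
s_1-s_2=\frac{w_2-w_1}n\Tr(G_1\Phi^T\Phi G_2)=\fh(\Tr G_1-\Tr G_2)+o\big(\Theta(w_1)+\Theta(w_2)\big).
\]
Choose $c_N$ so that $\Re\fs_N(\ri)=-\fh^{-1/3}\Re s(\fh^{2/3}\ri)$. Averaging the last display over $\zeta_2=\pm\ri$ shows that $\fs_N(\zeta)+\fh^{-1/3}s(\fh^{2/3}\zeta)\to0$ in every $L^p$, locally uniformly in $\zeta$. Moreover,
\[
\fh^2\Tr G_1^2=\fh^{2/3}\fs_N'(\zeta_1),\qquad\fh^3\Tr G_1G_j^2=-\fh\,\partial_{\zeta_j}\frac{\fs_N(\zeta_1)-\fs_N(\zeta_j)}{\zeta_1-\zeta_j}.
\]
So \eqref{e:micro} is \eqref{e:BH} for the law conditioned on $\mathcal V$. Theorem \ref{t:BH} and \eqref{e:tight} complete the proof.
\end{proof}

\section{Comparison: Proof of Theorem \ref{t:main}}\label{s:comp}

In this section $\cG^{\rm u}$ is the uniform simple graph and $H^{\rm u}$ is the matrix of Definition \ref{d:model}. We keep $\cG,H,E$ for the graph of large girth with the same potential. Let $o_0,\dots,o_{l+1}$ be a non-backtracking path. To \emph{plant a cycle} along it, delete the edges $o_0o_1$ and $o_lo_{l+1}$, and add $o_1o_l$ and $o_0o_{l+1}$.

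\begin{lemma}\label{l:couple}
There is a random list $3\le l_1,\dots,l_k\le R$, independent of $\cG$, with the following property. Choose independent uniform non-backtracking paths in $\cG$ with $l_i+1$ edges. There is a coupling under which, with probability $1-o(1)$, we have $k\le N^{2\delta}$, the $R$-neighborhoods of the paths are disjoint trees, and planting along the paths produces $\cG^{\rm u}$.
\end{lemma}

\begin{proof}
Take the list of lengths of the cycles of $\cG^{\rm u}$ of length at most $R$. By a first moment bound, $k\le N^{2\delta}$ with probability $1-o(1)$. Given the list, let $\mathsf X$ be the set of matchings of girth larger than $R$ together with $k$ paths as above. Let $\mathsf Y$ be the set of simple matchings with this list of short cycles, together with a labeling of the cycles, an oriented edge on each, and $k$ further oriented edges. In each set, all underlying matchings occur equally often.

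Let $\mathsf X'\subset\mathsf X$ be the part where the $R$-neighborhoods are disjoint trees. By \eqref{e:expose}, $|\mathsf X'|=(1-o(1))|\mathsf X|$. On $\mathsf X'$, planting creates exactly the prescribed short cycles. Marking the new edges gives an injection $\mathsf X'\to\mathsf Y$. Its image contains every element in which the $3R$-neighborhoods of the cycles and of the further edges are disjoint and contain no other cycle, since there the operation can be reversed. By a first moment bound, $\cG^{\rm u}$ with uniform marks fails this condition with probability $O(K^{20R}/N)=o(1)$. So planting maps the uniform law on $\mathsf X$ to the uniform law on $\mathsf Y$, up to a total variation error whose mean over the list is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\lambda=E+\fh^{2/3}\zeta$ with $\zeta\in\mathbb R$ fixed, or let $\lambda=E+\kappa_0/2$. We claim that with probability $1-o(1)$, $H$ and $H^{\rm u}$ have the same number of eigenvalues above $\lambda$.

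By Theorem \ref{t:girth}, with probability $1-o(1)$ the distance from $\lambda$ to the spectrum of $H$ is at least $N^{-2/3-\delta}$. Compare $G^\lambda=(\lambda-H)^{-1}$ with the resolvent at $\lambda+\ri N^{-2/3}$. Theorem \ref{t:rig} gives
\[
G^\lambda_{xx'}=\frac{\alpha^{\dist(x,x')}}{1-\alpha^2}+o(1),\qquad\frac1{N^2}\sum_{x,x'}|G^\lambda_{xx'}|^2\lesssim N^{7\delta-2/3}.
\]
Planting one cycle adds $\alpha(\mathsf a\mathsf b^T+\mathsf b\mathsf a^T)$ to $H$, where $\mathsf a=e_{o_1}-e_{o_{l+1}}$ and $\mathsf b=e_{o_l}-e_{o_0}$. Thus
\[
\det\big(1-\theta G^\lambda(H^{\rm u}-H)\big)=\det(1-\theta\mathsf M)
\]
for a $2k\times2k$ matrix $\mathsf M$. Vertices on different paths are independent and uniform. The off-diagonal blocks of $\mathsf M$ therefore have total expected squared Hilbert--Schmidt norm $O(N^{11\delta-2/3})$. Each diagonal block is, up to $o(1)$,
\[
\frac{\alpha}{1-\alpha^2}\begin{pmatrix}\alpha^{l-1}-2\alpha+\alpha^{l+1}&2-2\alpha^l\\2-2\alpha^l&\alpha^{l-1}-2\alpha+\alpha^{l+1}\end{pmatrix}.
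\]
Its largest eigenvalue is $(2\alpha+\alpha^l(1-\alpha))/(1+\alpha)\le1-\fc$. So the determinant does not vanish for $0\le\theta\le1$, and no eigenvalue of $H+\theta(H^{\rm u}-H)$ crosses $\lambda$. This proves the claim.

By the choice of $\kappa_0$ and Weyl's inequality, $H^{\rm u}$ has exactly one eigenvalue above $E+\kappa_0/2$ with probability $1-o(1)$. Theorem \ref{t:girth} now gives \eqref{e:airy}, together with its conditional version.

It remains to prove \eqref{e:E}. Put $F=E-\cX$ and $\ell^0=\ell/\av\ell-1$, so that $\|\ell^0\|_2\lesssim W$ and $\max|\ell^0|\lesssim1$. For two regular pairs, the convexity inequality \eqref{e:convex} gives
\begin{equation}\label{e:onesided}
F(\cG',V')\ge F(\cG,V)-\frac CN\sum_a|\ell^0_a|\Big(\rho\,\mathbf 1(\text{row $a$ of $P'-P$ is nonzero})+W\mathbf 1(V'_{x_a}\ne V_{x_a})\Big).
\end{equation}
We use Talagrand's convex distance inequality, for product measures and for uniform permutations \cite[Theorems 4.1.1 and 5.1]{Ta}. It implies the following for two sets of probability at least $\varepsilon$. There is a point $\sigma$ of the first set such that, for every vector $\gamma\ge0$, some point $\sigma'$ of the second set has $\sum_i\gamma_i\mathbf 1(\sigma_i\ne\sigma_i')\le C_\varepsilon|\gamma|$.

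Fix $\cG$, and suppose that the regular $V$ with $F\ge t$ and those with $F\le t'$ both have probability at least $\varepsilon$. Then \eqref{e:onesided} gives $t-t'\le C_\varepsilon W^2N^{-1/2}$.

Now fix $V$ and make the same assumption about $\cG$. Enlarge both sets by allowing $N^{2\delta}$ switchings. By Lemma \ref{l:couple}, the enlarged sets have probability at least $\fc\varepsilon$ in the configuration model. Generate that model by a uniform numbering of the half-edges, pairing the numbers $2j-1$ and $2j$. The partner of $c$ can change only if the number of $c$ or of $\bar c$ changes. So \eqref{e:onesided} gives $t-t'\le C_\varepsilon(\rho WN^{-1/2}+N^{2\delta-1})$.

Replace first $V$ and then $\cG$ by an independent copy. This shows that two independent copies of $F$ differ by $O_\bP(\rho WN^{-1/2}+N^{2\delta-1})$. We take $L$ to be a median of $F$. It lies in $[2,2+CW^2]$ by Proposition \ref{p:fold}.
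\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
The variable $N^{-1/2}\sum_x\xi_x$ converges to $\varsigma\mathfrak g$. Conditioning on the events $\{N^{-1/2}\sum_x\xi_x\le t\}$ in Theorem \ref{t:main} shows that it is asymptotically independent of the vector in \eqref{e:airy}. Both statements now follow from \eqref{e:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
We use radial test functions, as is usual for Lifshitz tails on trees \cite{BST,BS}. Fix a small $\gamma>0$, and put $r_1=\lfloor(1-\gamma)r\rfloor$ and $r_2=\lfloor r/\gamma\rfloor$. Let $F(k)=\sin(\pi k/(2r_1))$ for $k\le r_1$, and let $F$ then decrease linearly to $F(r_2)=0$. With probability $1-o(1)$, the graph contains $N^{1-o(1)}$ disjoint balls of radius $r_2+1$ that are trees. On such a ball put $f(x)=\alpha^kF(k)$, where $k\le r_2$ is the distance from $x$ to the center. Then
\[
|f|^2=\frac dK\sum_kF(k)^2\lesssim r,\qquad f^T(\alpha A-2)f=-\frac dK\sum_k(F(k+1)-F(k))^2 .
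\]
Call the ball good if $\xi_x\ge1-\gamma$ within distance $r_1$ of the center, and the sum of $\xi_xf(x)^2$ over the other vertices is at least $-1$. The first condition has probability at least $\exp(-C(\log N)^{1-\gamma})$. The second is independent of it and has probability $1-o(1)$, by Chebyshev's inequality. So with probability $1-o(1)$ there are $N^{1-o(1)}$ good balls. On each of them,
\[
\frac Kd\,f^T(H^{\rm u}-2)f\ge\frac{(1-\gamma)Wr_1}2-\frac{\pi^2+o(1)}{8r_1}-\frac1{r_2-r_1}-W\ge\fc Wr,
\]
if $\gamma$ is small in terms of $\fb-\pi^2/4$. The functions $f$ have disjoint, non-adjacent supports. The min-max principle finishes the proof.
\end{proof}

\appendix

\section{Expansion under the girth condition}

\begin{lemma}\label{l:exp}
Let $\bar P=(1+P)/2$. With overwhelming probability:
\begin{enumerate}
\item $\|\bar Pf\|_2\le(1-\fc)\|f\|_2$ whenever $\av f=0$;
\item at most a fraction $N^{-3/4}$ of the non-backtracking paths with $\lceil\log^2N\rceil$ edges visit some vertex twice.
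\end{enumerate}
\end{lemma}

\begin{proof}
Condition on at most $n/8$ pairs of the matching. For any two other half-edges $a,b$ we claim that
\begin{equation}\label{e:expose}
\bP(\bar a=b\mid\text{the exposed pairs})\le2/n .
\end{equation}
Indeed, if $\bar a=b$, there are at least $n/2$ unexposed half-edges $c$ for which switching to $\bar a=c$ is admissible. The original matching can be recovered from the result.

Expose $j=\lceil\log^2N\rceil$ independent uniform paths one after the other. A path can visit a vertex twice only if it starts at a vertex seen before, or exposes an edge leading to one. By \eqref{e:expose}, this has conditional probability $O(N^{-1}\log^6N)$. So the $j$-th moment of the fraction in the second claim is at most $(CN^{-1}\log^6N)^j$, and Markov's inequality proves that claim.

We next show that $\cG$ is an edge expander. Let $k\le\varepsilon N$ with $\varepsilon$ small. By \eqref{e:expose}, some $k$ vertices span at least $5k/4$ edges with probability at most $\binom Nk2^{dk}(Ck/N)^{5k/4}\le2^{-k}$. A graph of average degree at least $5/2$ and girth larger than $R$ has at least $N^\fc$ vertices \cite{AHL}. So with overwhelming probability every set of $k\le\varepsilon N$ vertices has at least $k/2$ boundary edges.

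Now consider the smallest boundary of a set of size between $\varepsilon N$ and $N/2$. In the configuration model it is at least $\fc N$ with probability bounded below, by \cite{Fr}. It changes by at most $2$ under a switching. By Azuma's inequality \cite[Theorem 2.19]{Wo}, it is at least $\fc N/2$ except with exponentially small probability. This survives the conditioning, since the girth exceeds $R$ with probability at least $\exp(-CN^\delta)$ \cite{MWW}.

Finally, for real $f$ we have $\av{f(1-P)f}=(2K)^{-1}\av{\sum_{c\sim a}(f_a-f_{\bar c})^2}$. Since $d\ge3$, these differences connect all $2d$ values $f_a,f_{\bar a}$ with $x_a=x$. The form therefore controls the oscillation of $f$ at each vertex and across each edge. Cheeger's inequality gives $\av{f(1-P)f}\ge\fc\|f\|_2^2$ for $\av f=0$. The first claim follows from $\|\bar Pf\|_2^2\le\|f\|_2^2-\frac12\av{f(1-P)f}$.
\end{proof}

By interpolation with $L^1$, the first claim implies, for $T=\lceil C\log N\rceil$,
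\begin{equation}\label{e:mix}
\|f-\av f\|_p\lesssim\|(1-P)f\|_p\quad(p=4/3,\ 2),\qquad\bar P^Tf\le2\av f\quad(f\ge0).
\end{equation}
In \eqref{e:mix} and below, $\bar P^T$ is the $T$-th power of $\bar P$.

\section{Proof of Propositions \ref{p:fold} and \ref{p:stab}}\label{a:fold}

We call $(\cG,V)$ \emph{regular} if the conclusions of Lemma \ref{l:exp} hold and \eqref{e:fold} has a solution satisfying \eqref{e:foldbd}. Put $\epsilon=E-2$ and $h(u)=u^2/(1+u)$. Then \eqref{e:fold} reads $(1-P)u=V-\epsilon+h(u)$ and $(1-P)\psi=h'(u)\psi$, with $\av\psi=1$.

Let $\hat h\ge0$ be a $C^2$ function that equals $h$ on $[-\rho,\rho]$, with $|\hat h'|\le5\rho$ and $0\le\hat h''\le3$. Let $\chi$ be the projection of $\mathbb R$ onto $[0,C_1]$. We first solve the truncated system
\begin{equation}\label{e:trunc}
(1-P)u=V-\epsilon+\hat h(u),\qquad(1-P)\psi=\hat h'(u)\chi(\psi),\qquad\av\psi=1 .
\end{equation}

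\begin{lemma}\label{l:trunc}
Assume \eqref{e:mix}. Then \eqref{e:trunc} has a solution with $\|u\|_2+\|\psi-1\|_2\lesssim W$. Suppose that $(u',\psi',\epsilon')$ has $\max|u'|\le\rho$, satisfies the first two equations up to errors bounded by $\sigma_a\ge0$, and has $\av{\psi'}=1+O(\|\sigma\|_{4/3})$. Then $\Delta=|u'-u|+|\psi'-\psi|$ satisfies
\begin{equation}\label{e:stab}
\|\Delta\|_{4/3}+|\epsilon'-\epsilon|\lesssim\|\sigma\|_{4/3},\qquad\Delta\le N^{o(1)}\Big(\sum_{k<T}\bar P^k\sigma+\|\sigma\|_{4/3}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma f$ be the mean zero solution of $(1-P)\Gamma f=f-\av f$. The operator $\Gamma$ is bounded on $L^2$. For $|t|\le\rho/2$, the equations
\[
u=t+\Gamma(V+\hat h(u)),\qquad\psi=1+\Gamma(\hat h'(u)\chi(\psi))
\]
are solved in turn by contraction, continuously in $t$. The solutions have $\|u-t\|_2\lesssim W$ and $\|\psi-1\|_2\lesssim\|u\|_2$. Hence $\av{\hat h'(u)\chi(\psi)}=(2+o(1))t+O(W)$, which vanishes for some $t=O(W)$. With $\epsilon=\av V+\av{\hat h(u)}$ this solves \eqref{e:trunc}.

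Put $\mathsf d=u'-u$ and $\mathsf e=\psi'-\psi$. Then
\[
(1-P)\mathsf d=O(\rho)\mathsf d-(\epsilon'-\epsilon)+O(\sigma),\qquad(1-P)\mathsf e=O(\rho)\mathsf e+\beta\mathsf d+O(\sigma).
\]
Here $\beta$ is $\chi(\psi)$ times a difference quotient of $\hat h'$, so $0\le\beta\le C$. Also $\av\beta\ge1$, because $|u_a|\le\rho$ and $\psi_a\ge0.9$ for all but $o(n)$ half-edges. In the $L^{4/3}$ norm, the first equation gives $\|\mathsf d-\av{\mathsf d}\|+|\epsilon'-\epsilon|\lesssim\rho\|\mathsf d\|+\|\sigma\|$. The second gives $\|\mathsf e\|\lesssim\|\mathsf d\|+\|\sigma\|$, and its average gives $|\av{\mathsf d}|\lesssim\|\mathsf d-\av{\mathsf d}\|+\rho\|\mathsf e\|+\|\sigma\|$. Together these prove the first bound.

The vector $f=|\mathsf d|+\rho|\mathsf e|$ satisfies $f\le(1+C\rho)\bar Pf+C(\sigma+|\epsilon'-\epsilon|)$. Iterate this $T$ times. The second bound follows from \eqref{e:mix} and $(1+C\rho)^T=N^{o(1)}$.
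\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fold}]
Uniqueness and the $L^2$ bounds follow from Lemma \ref{l:trunc} with $\sigma=0$, and $E-2-\cX=\av{h(u)}$. It remains to show that the solution of \eqref{e:trunc} satisfies \eqref{e:foldbd} with overwhelming probability. We compare it with a solution on the tree.

Consider the infinite rooted $K$-ary tree with i.i.d.\ potentials. For a function of the potentials, let $P$ average its values on the $K$ subtrees of the root, and let $\av\cdot$ be the expectation. By independence, $P$ has norm $K^{-1/2}$ on mean zero functions in $L^2$. The first part of the proof of Lemma \ref{l:trunc} applies. It gives a solution of \eqref{e:trunc} with $\|u\|_2+\|\psi-1\|_2\lesssim W$ and $0\le\epsilon\lesssim W^2$. Evaluating it on subtrees assigns values $(u,\psi)$ to every vertex.

Resampling a potential at depth $k$ affects only that vertex and its ancestors. By \eqref{e:trunc}, it changes $(u,\psi)$ at the root by at most
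\[
CW(k+1)\big((1+C\rho)/K\big)^k\lesssim WK^{-0.9k}.
\]
The squares of these influences sum to $O(W^2)$. So by the bounded differences inequality, Lipschitz functions of $(u,\psi)$ are sub-Gaussian at scale $W$. Choose $\gamma>0$ with $(1+\gamma)\sqrt\fb<\pi/2$, and put $r_0=\lceil(1+\gamma)r\rceil$. The values at depth $r_0$ are at least $(\log N)^{1+\gamma}$ independent copies. With overwhelming probability, the averages of $|u|$ and $|\psi-1|$ over that level are therefore $O(W)$. We work on this event.

Define $f_0=0$ and $f_{j+1}-\hat h(f_{j+1})=f_j+\fb/r^2$. After rescaling, this is an Euler scheme for the Riccati equation $F'=\fb+F^2$. If $C_0$ is large, then
\[
rf_{r_0}\to\sqrt\fb\tan\big((1+\gamma)\sqrt\fb\big)\le C_0/4 .
\]
The finiteness of this limit is where we use $\fb<\pi^2/4$. The map $u\mapsto u-\hat h(u)$ has slope between $1-5\rho$ and $1+5\rho$, and $V-\epsilon\le\fb/r^2$. Hence $(u-f_{j+1})_+\le(1+6\rho)P(u-f_j)_+$. Since $\rho r_0=O(1)$, iteration gives $u\le f_{r_0}+O(W)\le\rho/2$ at the root. In the other direction, $u\ge Pu-CW$ gives $u\ge-\rho/2$ for large $C_0$.

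The second equation shows that $\psi$ equals $P\psi$ times a factor in $[1-6\rho,1+6\rho]$. So $\psi$ at the root is an average of its values at depth $r_0$, multiplied by factors that are bounded above and below in terms of $C_0$. For $C_1$ large, this gives $2/C_1\le\psi\le C_1/2$.

Let $(u^\circ,\psi^\circ)$ be the conditional expectation of $(u,\psi)$ given the potentials up to depth $R/4$. The squared influences beyond that depth sum to $O(N^{-\fc})$. So $|u-u^\circ|+|\psi-\psi^\circ|\le N^{-\fc}$ with overwhelming probability, after decreasing $\fc$.

Now evaluate $(u^\circ,\psi^\circ)$ on $\cG$, using for each $a$ the tree that grows from $x_a$ away from $x_{\bar a}$. By the girth condition, its potentials up to depth $R/4+1$ are independent. With overwhelming probability, the resulting vectors satisfy the above bounds and the first two equations of \eqref{e:trunc} up to $O(N^{-\fc})$ at every $a$. By bounded differences, also $\av{\psi^\circ}=1+O(N^{-\fc})$. By \eqref{e:stab}, the exact solution on $\cG$ is uniformly within $N^{-\fc+o(1)}$ of them. It therefore satisfies \eqref{e:foldbd} and solves \eqref{e:fold}.
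\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stab}]
Let $(\cG,V)$ and $(\cG',V')$ be any two regular pairs. Subtract their equations and use the convexity of $h$ together with $1-h'(u)=m^{-2}$. This gives
\[
(m^{-2}-P)(u'-u)\ge(P'-P)u'+V'-V-(E'-E).
\]
Averaging against $\ell$ annihilates the left side, by \eqref{e:ell}. Hence
\begin{equation}\label{e:convex}
\av\ell(E'-E)\ge\av{\ell\,(P'-P)u'}+\av{\ell\,(V'-V)}.
\end{equation}
For a switching, $\tilde P-P$ is nonzero only in the $4K$ rows $c$ with $c\sim i$ for some $i\in S$. Using \eqref{e:convex} in both directions gives $|\nabla E|\lesssim\rho/N$.

The solution for $\tilde\cG$ satisfies the equations for $\cG$ with a bounded error $\sigma$ supported on these rows. So the first bound in \eqref{e:stab} gives $\sum\Delta_c^{4/3}\lesssim1$.

Let $i\in U$, so that $\sigma_i=0$. Then $(\bar P^k\sigma)_i$ is at most a constant times the probability that a non-backtracking walk, leaving $x_i$ away from $x_{\bar i}$, reaches one of the four endpoints within $T$ steps. Reaching an endpoint of the edge chosen independently of $i$ has average probability $O(T/N)$. Reaching an endpoint of the other edge produces, after we prepend at most two edges, a uniform non-backtracking path that visits a vertex twice. By Lemma \ref{l:exp} this has average probability at most $N^{-3/4}$. The second bound in \eqref{e:stab} now gives $\av{\Delta_U}\le N^{-3/4+o(1)}$. Since $\Delta$ is bounded, the last claim follows.
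\end{proof}

\section{Universal cover calculations}\label{a:cover}

Let $H^\cov$ be the lift of $H$ to the universal cover, and let $G^\cov$ be its resolvent. Its diagonal entries depend only on the underlying vertex of $\cG$.

\begin{lemma}\label{l:cover}
For a regular pair and $w\in\cD_+$,
\[
|\Im G^\cov_{xx}|\lesssim\sqrt\eta,\qquad G^\cov_{xx'}=\frac{\alpha^{\dist(x,x')}}{1-\alpha^2}+O(\kappa_0^{1/2}).
\]
\end{lemma}

\begin{proof}
Eliminate the vertices of a finite ball of the cover, starting from the leaves. By \eqref{e:fold}, the pivots of $E-H^\cov$ are at least $1/m_a$, and at least $1/g_x$ at the center. So $H^\cov\le E$.

For $0<t\le1$, the cavity Green's functions $m^t$ of the cover at $E+t$ satisfy $0<m^t\le m$ and the first equation of \eqref{e:fold} with $E+t$ in place of $E$. Thus $f=m-m^t$ solves $f=m(m-f)(t+Pf)$. At a half-edge where $f/\psi$ is maximal we have $(Pf)_a\le f_a/m_a^2$, and hence $f_a^2\le m_a^3t$. By \eqref{e:foldbd}, $\max f\lesssim\sqrt t$.

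It follows that $G^\cov_{xx}(E+t)=g_x+O(\sqrt t)$. Comparing $t$ with $2t$ shows that the spectral measure at $x$ gives mass $O(t^{3/2})$ to $[E-t,E]$. This proves the first bound. It also shows that the entries of $G^\cov(E+w)-G^\cov(E+|w|)$ are $O(|w|^{1/2})$. Finally, $G^\cov_{xx'}(E+t)$ equals $G^\cov_{xx}(E+t)$ times the product of the factors $\alpha m^t_a$ along the path from $x$ to $x'$. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:coarse}]
On a fixed interval, $\lambda\mapsto1/(z-\lambda)$ is approximated by polynomials of degree $k$ with error $O(\eta^{-2}e^{-\fc k\eta})$. For $\eta\ge\eta_0$ take $k=\lfloor R/3\rfloor$. By the girth condition, a polynomial of this degree has the same entries at $H$ and at $H^\cov$ within distance $k$, and vanishing entries beyond. So the first claim follows from Lemma \ref{l:cover}.

For the second claim it suffices, by the same lemma, to show that with overwhelming probability
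\begin{equation}\label{e:avgcov}
\frac1N\sum_x|G_{xx}(z)-G^\cov_{xx}(z)|\le N^{-1/5}\qquad\text{for all }|z|\le3,\ \Im z\ge N^{-\delta}.
\end{equation}
We work first in the unconditioned configuration model, and bound the mean by the polynomial method of \cite{CGTV}.

Keep $W$ fixed, and let $f$ be a real polynomial of degree $k$ with $|f|\le1$ on a fixed interval containing all the spectra. Expand $X_N=\bE(f(H)_{11}-f(H^\cov)_{11})^2$ over pairs of walks from the vertex $1$, and group them by the subgraph they explore. A type of subgraph with $\mathsf v$ vertices and $\mathsf e\le2k$ edges contributes a coefficient independent of $N$ times
\[
\frac{(N-1)\cdots(N-\mathsf v+1)}{(Nd-1)(Nd-3)\cdots(Nd-2\mathsf e+1)}.
\]
Trees contribute zero, and all other types have $\mathsf e\ge\mathsf v$. So $X_N\prod_{j=1}^{2k}(1-(2j-1)/(Nd))$ is a polynomial in $1/N$ of degree at most $2k$ that vanishes at $0$. It is bounded by $4$ at $1/N'$ for all even $N'\ge Ck^2$. These points are spaced at most $2/(Ck^2)^2$ apart in $[0,1/(Ck^2)]$. By the Markov brothers' inequality, the derivative of the polynomial is $O(k^4)$ on this interval. Hence $X_N\lesssim k^4/N$. With $k=\lceil N^\delta\log^2N\rceil$, this shows that the mean of the left side of \eqref{e:avgcov} is at most $N^{4\delta-1/2}$.

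Under a switching or a change of one potential, $H$ changes by $O(1)$ in trace norm. So the diagonal entries of $G$ change by $O(N^{2\delta})$ in total. The same holds for $G^\cov$. To see this, let $\mathbb F$ be the free group generated by the edges of the two graphs, and lift both graphs to $\{1,\dots,N\}\times\mathbb F$. Each lift is a disjoint union of universal covers. Both lifted operators are $\mathbb F$-equivariant, and their difference has trace norm $O(1)$ for the trace that sums the diagonal entries at the points $(x,\mathrm{id})$.

By Azuma's inequality, the left side of \eqref{e:avgcov} exceeds its mean by $N^{-1/4}$ with probability at most $\exp(-N^{0.4})$. This survives a union bound over a polynomial net of $z$. It also survives the conditioning on the girth, which has probability at least $\exp(-CN^\delta)$.
\end{proof}

\end{document}
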